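\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\bf Hilbert's Nineteenth Problem in\\ Almost-Periodic Homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much smoothness survives the homogenization of a uniformly convex, almost-periodic Lagrangian. For quasi-periodic Lagrangians with arbitrary frequencies, analyticity is preserved. For uniformly almost-periodic, asymptotically quadratic Lagrangians, the effective Lagrangian is $C^\infty$ but may fail to be analytic. For Besicovitch almost-periodic Lagrangians it need not be $C^{2,\beta}$. The positive results require no Diophantine condition, no rate of homogenization and no smallness. They rest on a Calder\'on--Zygmund estimate that uses only unique ergodicity, and that also removes the decay condition from the $W^{1,p}$ estimates of Armstrong and Shen. We further prove uniform Lipschitz estimates for nonlinear quasi-periodic equations and a Liouville theorem.
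\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the regularity theory of functionals
$$
\int_\Omega L(\tau_{x/\e}\omega,\nabla u)\,dx,\qquad u:\Omega\subset\R^d\to\R,\quad d\ge2,
$$
whose integrands oscillate almost-periodically. Here $(\tau_x)_{x\in\R^d}$ is a continuous action on a compact metric space $X$, and $\omega\in X$. We assume that the action has exactly one invariant probability measure $\PP$, with expectation $\E$. The basic example is the hull of a uniformly almost-periodic function. We always assume that
\begin{equation}\label{convex}
L(\omega,0)=0,\qquad D_pL(\omega,0)=0,\qquad \mu I\le D_p^2L(\omega,p)\le\mu^{-1}I,
\end{equation}
where $0<\mu\le 1$, and we write $a=D_pL$. For $\e=1$ the Euler--Lagrange equation is
\begin{equation}\label{EL}
\dv a(\tau_x\omega,\nabla u)=0.
\end{equation}
As $\e\to0$, minimizers converge to minimizers of $\int_\Omega\overline L(\nabla u)$, where
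\begin{equation}\label{Lbar}
\overline L(p)=\min_{v\in p+V}\E\, L(\cdot,v)
\end{equation}
and $V\subset L^2(X;\R^d)$ is the space of mean-zero potential fields \cite{JKO}. The minimizer $v_p$ in \eqref{Lbar} is $p$ plus the gradient of the corrector.

Hilbert's nineteenth problem asks whether the minimizers of an analytic, uniformly convex functional are analytic. By the theorem of De Giorgi and Nash and the classical theory, homogenized minimizers are smooth if $\overline L$ is smooth, and analytic if $\overline L$ is analytic. The question in homogenization is therefore whether $\overline L$ inherits the regularity of $L$. We work under one of the following two hypotheses.

\begin{itemize}
\item[(Q)] \emph{Quasi-periodic case.} $X=\T^N=(\R/2\pi\Z)^N$ and $\tau_x\theta=\theta+Mx$, where $M\in\R^{N\times d}$ and $M^Tn\ne0$ for $n\in\Z^N\setminus\{0\}$. Moreover, $L\in C^\infty(\T^N\times\R^d)$ and
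\begin{equation}\label{theta-Lip}
|a(\theta,p)-a(\theta',p)|\le K_0|\theta-\theta'|\,|p|.
\end{equation}
\item[(U)] \emph{Uniformly almost-periodic, or uniquely ergodic, case.} For each $k\ge2$, $D_p^kL$ is continuous and bounded on $X\times\R^d$. Moreover,
$$
|D_p^2L(\tau_x\omega,p)-D_p^2L(\omega,p)|\le K_0|x|,
$$
and $D_p^2L(\omega,p)$ converges to a limit $A_\infty(\omega)$ as $|p|\to\infty$, uniformly in $\omega$.
\end{itemize}
The condition on $M$ in (Q) is a normalization, as one may always restrict to the closure of an orbit. We say that $L$ is \emph{analytic in $p$} if it extends to a smooth function on $\T^N\times U$ that is holomorphic in $p$, for some neighborhood $U$ of $\R^d$ in $\mathbb C^d$.

Our main results are the next three theorems.

\begin{theorem}\label{thm-Q}
Assume \eqref{convex} and {\rm(Q)}. Then $(p,\theta)\mapsto v_p(\theta)$ is $C^\infty$ on $\R^d\times\T^N$, and $\overline L\in C^\infty(\R^d)$. If $L$ is analytic in $p$, then $\overline L$ is real analytic. If $L$ is real analytic in $(\theta,p)$, then so is $v_p(\theta)$.
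\end{theorem}

\begin{theorem}\label{thm-U}
Assume \eqref{convex} and {\rm(U)}. Then $p\mapsto v_p$ is a $C^\infty$ map from $\R^d$ to $L^q(X)$ for every $q<\infty$, and $\overline L\in C^\infty(\R^d)$.
\end{theorem}

Neither theorem extends to the next larger class of coefficients.

\begin{theorem}\label{thm-ex}
There are Lagrangians $L=\frac12A(\omega)p\cdot p+G(p)$ satisfying \eqref{convex}, with $G$ holomorphic in a complex strip about $\R^d$, and with the following properties.
\begin{itemize}
\item[\rm(i)] $A$ is smooth and uniformly almost-periodic and {\rm(U)} holds, but the Taylor series of $\overline L$ at $0$ has radius of convergence zero.
\item[\rm(ii)] Given $\beta\in(0,1)$: $A$ is almost-periodic in the sense of Besicovitch and {\rm(U)} holds except that $A$ is only measurable on $X$, with almost every realization smooth. However, $\overline L$ is not $C^{2,\beta}$ in any neighborhood of $0$.
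\end{itemize}
\end{theorem}

For periodic $L$, Theorem \ref{thm-Q} follows from the elliptic regularity of the cell problem. For quasi-periodic $L$ the cell problem on $\T^N$ is elliptic only along $d$-dimensional leaves, so that one needs a substitute for the De Giorgi--Nash theorem in the transversal directions. Suppose in addition that Kozlov's condition $|M^Tn|\ge c|n|^{-\nu}$ holds. Dividing Fourier coefficients then gives $v_p=p+M^T\nabla_\theta\chi_p$ with $\chi_p\in C^\infty(\T^N)$. Thus \eqref{EL} has a smooth solution $p\cdot x+\chi_p(\theta+Mx)$ for \emph{every} slope $p$. For linear equations this is Kozlov's theorem \cite{Ko}; see \cite{AGK,SZ} for almost-periodic extensions. For nonlinear equations, quasi-periodic solutions have been constructed perturbatively by KAM methods, as in Moser \cite{Mo}.

Hilbert's problem was brought into homogenization by Armstrong, Ferguson and Kuusi \cite{AFK1,AFK2}, who proved that $\overline L$ is smooth for random media with a finite range of dependence; see also Fischer and Neukamm \cite{FN}. Those arguments depend on an algebraic rate of homogenization. No such rate is available under (Q) or (U). We are not aware of earlier results on the analyticity of $\overline L$ for non-periodic media with $d\ge 2$ outside perturbative regimes. We do not know whether the condition at infinity in (U) can be dropped.

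The proofs require gradient estimates for linearized equations. For linear systems with uniformly almost-periodic coefficients, Armstrong and Shen \cite{AS} obtained uniform Lipschitz and $W^{1,p}$ estimates under a logarithmic decay condition on a modulus of almost periodicity. Niu and Zhuge \cite{NZ} proved the $W^{1,p}$ estimates for H\"older quasi-periodic coefficients with arbitrary frequencies. We show that these estimates need no quantitative hypothesis at all.

\begin{theorem}\label{thm-CZ}
Let $A(y)=(a_{ij}^{\alpha\beta}(y))$, $1\le\alpha,\beta\le m$, be real and uniformly almost-periodic, with $A\xi\cdot\xi\ge\mu|\xi|^2$ for $\xi\in\R^{m\times d}$. Let $\Omega$ be a bounded $C^{1,\alpha}$ domain and $1<q<\infty$. Suppose that $u_\e\in W^{1,q}(\Omega;\R^m)$ solves $\dv(A(x/\e)\nabla u_\e+f)=0$ in $\Omega$, with either $u_\e=0$ or $n\cdot(A(x/\e)\nabla u_\e+f)=0$ on $\partial\Omega$. Then
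$$
\|\nabla u_\e\|_{L^q(\Omega)}\le C\|f\|_{L^q(\Omega)},
$$
where $C$ depends only on $q$, $A$ and $\Omega$.
\end{theorem}

The next estimate is the reason why (Q) contains no condition at infinity. For linear equations, Lipschitz estimates with arbitrary frequencies were recently proved by Niu, Wang, Xu and Zhuge \cite{NWXZ}, through a frequency decomposition of correctors.

\begin{theorem}\label{thm-Lip}
Let $L$ satisfy \eqref{convex} and \eqref{theta-Lip}, and let $M$ be any real $N\times d$ matrix. If $\dv a(\theta+Mx,\nabla u)=0$ in a ball $B$, then
$$
\|\nabla u\|_{L^\infty(\frac12B)}\le C\Big(\fint_B|\nabla u|^2\Big)^{1/2},
$$
where $C$ depends only on $d$, $N$, $\mu$ and $K_0$.
\end{theorem}

Finally, we extend the Liouville theorem of Moser and Struwe \cite{MS} for periodic equations. For linear equations with ergodic coefficients, see Gloria, Neukamm and Otto \cite{GNO}.

\begin{theorem}\label{thm-Liou}
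Assume \eqref{convex}. The following holds for every $\omega$ under {\rm(Q)}, and for almost every $\omega$ under {\rm(U)}. If $u$ solves \eqref{EL} in $\R^d$ and $\limsup_{r\to\infty}r^{-2}\fint_{B_r}|u|^2<\infty$, then $\nabla u(x)=v_p(\tau_x\omega)$ for some $p\in\R^d$.
\end{theorem}

Here is the idea of the proof of Theorems \ref{thm-Q} and \ref{thm-U}. The derivatives of $v_p$, in $p$ and in $\theta$, solve linear equations with coefficient $b_p=D_p^2L(\cdot,v_p)$. If these equations have $L^q$ estimates for all $q$, one may differentiate indefinitely, and under (Q) the Sobolev imbedding on $\T^N$ gives transversal regularity. The difficulty is that $b_p$ is only known to be measurable on $X$, and Section 7 shows that $L^q$ estimates fail for such fields in general. We use the improvement of flatness scheme of \cite{ASm,AS} to show that correctors are flat on \emph{every} large ball, although their slopes may drift. It follows that on every large ball $b_p$ is close to one of finitely many continuous fields. This suffices for the real-variable method of Caffarelli and Peral \cite{CP}, in the form given by Shen \cite{Sh}. As in \cite{AD,DO}, that method is applied to averages of the gradient at a fixed large scale.

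We end the introduction with some notation. For a ball $B$ we write $\|g\|_B=(\fint_B|g|^2)^{1/2}$, and $tB$ is the concentric dilate. We set $B_r=B(0,r)$. When $\omega$ is fixed, a function $g$ on $X$ is identified with its realization $x\mapsto g(\tau_x\omega)$. Constants $C,c>0$ may change from line to line.

\section{Correctors and approximate correctors}

Let $C^1(X)$ consist of the continuous functions with continuous first derivatives along the action. Then $V$ is the $L^2$ closure of $\{\nabla\phi:\phi\in C^1(X)\}$. Let $S$ be the closure of the fields $(\dv\sigma)_i=\partial_k\sigma_{ik}$, with $\sigma$ skew-symmetric and in $C^1(X)$. We have $L^2(X;\R^d)=V\oplus S\oplus\R^d$; see \cite[Chapter 7]{JKO}. If $\Pi$ is the orthogonal projection onto $V$, then $v_p$ is characterized by
$$
v_p\in p+V,\qquad \Pi a(\cdot,v_p)=0.
$$
The effective map $\overline a(p)=\E\,a(\cdot,v_p)=D\overline L(p)$ satisfies
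\begin{equation}\label{mono}
(\overline a(p)-\overline a(p'))\cdot(p-p')=\E\big[(a(\cdot,v_p)-a(\cdot,v_{p'}))\cdot(v_p-v_{p'})\big].
\end{equation}
Hence $\|v_p-v_{p'}\|_{L^2(X)}\le C|p-p'|$, and both $a$ and $\overline a$ belong to the class $\mathcal M$ of maps $a(x,p)$, measurable in $x$, such that
$$
a(x,0)=0,\quad (a(x,p)-a(x,p'))\cdot(p-p')\ge\mu|p-p'|^2,\quad |a(x,p)-a(x,p')|\le\mu^{-3}|p-p'|.
$$
For almost every $\omega$, the realization of $v_p$ is the gradient of an entire solution $\ell_p$ of \eqref{EL}. By the ergodic theorem, $\inf_c\|\ell_p-p\cdot x-c\|_{B_r}=o(r)$ as $r\to\infty$.

Unique ergodicity enters through the fact that
\begin{equation}\label{UE}
\sup_{\omega\in X}\Big|\fint_{B_r}g(\tau_x\omega)\,dx-\E g\Big|\to0\quad\text{as } r\to\infty,
\end{equation}
uniformly for $g$ in compact subsets of $C(X)$.

To handle large slopes, let $a_\lambda(\omega,p)=\lambda^{-1}a(\omega,\lambda p)$. Its cell solutions and effective map are $v^\lambda_p=\lambda^{-1}v_{\lambda p}$ and $\overline a_\lambda(p)=\lambda^{-1}\overline a(\lambda p)$. Under (U) we put $a_\infty(\omega,p)=A_\infty(\omega)p$ and $\mathcal I=[1,\infty]$. Under (Q) we put $\mathcal I=[1,\Lambda_0]$, with $\Lambda_0<\infty$ arbitrary but fixed. In both cases $\mathcal I$ is compact and $\lambda\mapsto a_\lambda$ is continuous for the norm $\sup|a(\omega,p)|/(1+|p|)$. By monotonicity, $v_p^\lambda\in L^2(X)$ and $\overline a_\lambda(p)$ depend continuously on $(\lambda,p)\in\mathcal I\times\R^d$.

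\begin{lemma}\label{approx}
Given $\eta,K>0$, there exist $R>0$ and a finite set $\Phi$ of pairs $(\phi,\sigma)$ in $C^1(X)$, with $\sigma$ skew-symmetric, that have the following property. For each $\lambda\in\mathcal I$ and $|p|\le K$ there is $(\phi,\sigma)\in\Phi$ such that $\|p+\nabla\phi-v^\lambda_p\|_{L^2(X)}\le\eta$ and
$$
r^{-1}(\|\phi\|_\infty+\|\sigma\|_\infty)+\|a_\lambda(\cdot,p+\nabla\phi)-\overline a_\lambda(p)-\dv\sigma\|_B\le\eta
$$
for every $\omega$ and every ball $B$ of radius $r\ge R$.
\end{lemma}

\begin{proof}
Fix $(\lambda,p)$. Since $a_\lambda(\cdot,v_p^\lambda)-\overline a_\lambda(p)\in S$, we can choose $(\phi,\sigma)$ so that both $p+\nabla\phi-v_p^\lambda$ and
$$
g=a_\lambda(\cdot,p+\nabla\phi)-\overline a_\lambda(p)-\dv\sigma
$$
have norm less than $\eta/2$ in $L^2(X)$. With $(\phi,\sigma)$ fixed, $g\in C(X)$ depends continuously on $(\lambda,p)$. So the same pair works on a neighborhood of $(\lambda,p)$. Take a finite subcover and apply \eqref{UE} to $|g|^2$.
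\end{proof}

\section{Improvement of flatness}

Throughout this section $a\in\mathcal M$, the map $\overline a\in\mathcal M$ is independent of $x$, and constants depend only on $d$ and $\mu$. Let $B$ be a ball of radius $r$. Given $p$, a function $\phi\in H^1(B)$ and a skew-symmetric $\sigma\in H^1(B)$, put $g=a(\cdot,p+\nabla\phi)-\overline a(p)-\dv\sigma$. Define
$$
e_B(p)=\inf_{\phi,\sigma}\big\{r^{-1}(\|\phi\|_B+\|\sigma\|_B)+\|g\|_B\big\}.
$$
Since $\dv\dv\sigma=0$, Caccioppoli's inequality shows that every solution of $\dv a(x,\nabla u)=0$ in $B$ satisfies
\begin{equation}\label{Cacc}
\|\nabla u-p-\nabla\phi\|_{\frac34B}\le C\big\{r^{-1}\inf_c\|u-p\cdot x-c\|_B+r^{-1}\|\phi\|_B+\|g\|_B\big\}.
\end{equation}
Taking $u=0$ gives a bound for $\|p+\nabla\phi\|_{\frac34B}$.

The next lemma is a quantitative form of Minty's monotonicity argument.

\begin{lemma}\label{Minty}
Let $0<h\le h_0(d,\mu)$ and $P_h=\{p\in h^d\Z^d:|p|\le h^{-d}\}$. Suppose that $e_B(p)<e\le1$ for all $p\in P_h$. If $\dv a(x,\nabla u)=0$ in $B$, then there is a solution of $\dv\overline a(\nabla\overline u)=0$ in $\frac14B$ such that
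$$
r^{-1}\|u-\overline u\|_{\frac14B}\le C(h+h^{-C}e)^{1/2}\|\nabla u\|_B,
$$
provided that $\|\nabla u\|_B=1$. The same bound holds with $\|\nabla u\|_B$ replaced by $1$ if $\|\nabla u\|_B\le1$.
\end{lemma}

\begin{proof}
We may assume that $B=B_1$, $\int_Bu=0$ and $\|\nabla u\|_B\le1$. Let $\rho$ be a standard even mollifier at scale $h$. Set
$$
a_u=a(\cdot,\nabla u),\qquad G=\rho*\nabla u,\qquad Q=\rho*a_u,\qquad D=\rho*(a_u\cdot\nabla u)-Q\cdot G.
$$
On $B_{1/2}$ we have $|G|+|Q|\le Ch^{-d/2}$.

For $p\in P_h$ choose $\phi,\sigma$ for which the quantity defining $e_B(p)$ is less than $e$. By monotonicity,
$$
\rho*\big[(a_u-\overline a(p)-\dv\sigma-g)\cdot(\nabla u-p-\nabla\phi)\big]\ge0.
$$
Expand this product. In the terms $(a_u-\overline a(p))\cdot\nabla\phi$ and $\dv\sigma\cdot(\nabla u-p-\nabla\phi)$, integrate by parts, using $\dv a_u=0$ and the skew-symmetry of $\sigma$, so that the derivative falls on $\rho$. These terms, and those containing $g$, are $O(h^{-C}e)$, since $\|\nabla\phi\|_{B_{3/4}}\le Ch^{-d}$ by \eqref{Cacc}. Thus
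\begin{equation}\label{M1}
0\le D+(Q-\overline a(p))\cdot(G-p)+Ch^{-C}e\quad\text{on }B_{1/2},\quad\text{for all }p\in P_h.
\end{equation}

At a given point, let $p^*$ solve $p^*+\overline a(p^*)=G+Q$. Then $|p^*|\le Ch^{-d/2}$ and
$$
(Q-\overline a(p^*))\cdot(G-p^*)=-|G-p^*|^2\le-c|Q-\overline a(G)|^2.
$$
Applying \eqref{M1} with the point of $P_h$ nearest to $p^*$, we obtain
$$
c|Q-\overline a(G)|^2\le D+Ch+Ch^{-C}e\quad\text{on }B_{1/2}.
$$
Let $0\le\zeta\in C_0^\infty(B_{1/2})$ equal $1$ on $B_{1/4}$. As $a_u$ and $Q$ are divergence-free,
$$
\int\zeta D=\int a_u\cdot\big\{\rho*((\rho*u)\nabla\zeta)-u\nabla(\rho*\zeta)\big\}=O(h).
$$
Hence $\|Q-\overline a(G)\|^2_{B_{1/4}}\le C(h+h^{-C}e)$.

Let $\overline u$ solve $\dv\overline a(\nabla\overline u)=0$ in $B_{1/4}$, with boundary data $\rho*u$. The energy estimate gives $\|\nabla\overline u-G\|_{B_{1/4}}\le C\|Q-\overline a(G)\|_{B_{1/4}}$. The lemma follows from Poincar\'e's inequality and $\|u-\rho*u\|_{B_{1/4}}\le Ch$.
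\end{proof}

For a function $u$ define
$$
H(r)=r^{-1}\min_{\xi,c}\|u-\xi\cdot x-c\|_{B_r},
$$
and let $\xi(r)$ be the minimizing slope. If $u$ is a solution in $B_r$, then $\|\nabla u\|_{B_{r/2}}\le C(H(r)+|\xi(r)|)$. The following step is the basis of the scheme in \cite{ASm,AS}.

\begin{lemma}\label{step}
There is $\gamma=\gamma(d,\mu)\in(0,\frac1{16})$ with the following property. If $u\in L^2(B_r)$, and $\dv\overline a(\nabla\overline u)=0$ in $B_{r/8}$, then
$$
H(\gamma r)\le\tfrac12H(r)+Cr^{-1}\|u-\overline u\|_{B_{r/8}},\qquad |\xi(\gamma r)-\xi(r)|\le C_1H(r).
$$
\end{lemma}

\begin{proof}
For any $\xi$, the function $\overline u-\xi\cdot x$ solves an equation of the same type as $\overline u$. The De Giorgi--Nash theorem, applied to its difference quotients, gives $H_{\overline u}(\gamma r)\le C\gamma^\alpha H_{\overline u}(r/8)$ for some $\alpha>0$. Choose $\gamma$ small and use the triangle inequality. The second bound holds because the two affine approximations differ by at most $CrH(r)$ in $\|\cdot\|_{B_{\gamma r}}$.
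\end{proof}

\section{$W^{1,p}$ estimates and proof of Theorem \ref{thm-CZ}}

In this section we allow systems. A coefficient field $b$ is called \emph{elliptic} if $b\xi\cdot\xi\ge\mu|\xi|^2$ and $|b|\le\mu^{-1}$. The essential point of the next lemma is that only $R$ depends on the field $b_0$.

\begin{lemma}\label{linear}
For each $\eta>0$ there is $\delta=\delta(\eta,d,m,\mu)>0$ such that the following holds. For each continuous elliptic field $b_0$ on $X$ there are $R=R(b_0,\eta)$ and a continuous field $Z$ on $X$, with $\|Z\|_{B'}\le C$ for every $\omega$ and every ball $B'$ of radius at least $R$, that have the following property.

Let $B$ have radius $r\ge R$, and let $b$ be a measurable elliptic field with $\|b-b_0(\tau_\cdot\omega)\|_{4B}\le\delta$ for some $\omega$. If $\dv(b\nabla w)=0$ in $4B$, then there is $w_0\in C^2(3B)$ such that
\begin{align*}
\sup_{3B}\big(|\nabla w_0|+r|\nabla^2w_0|\big)&\le C\|\nabla w\|_{4B},\\
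r^{-1}\|w-w_0\|_{3B}+\|\nabla w-Z\nabla w_0\|_{3B}&\le\eta\|\nabla w\|_{4B}.
\end{align*}
Here $C$ depends only on $d$, $m$ and $\mu$.
\end{lemma}

\begin{proof}
We use scalar notation and normalize $\|\nabla w\|_{4B}=1$. Let $\overline b$ be the homogenized matrix of $b_0$, and let $0<\eta'<1$. As in Lemma \ref{approx}, there are $\phi_j,\sigma_j\in C^1(X)$ and $R$ such that
$$
b_0(e_j+\nabla\phi_j)=\overline be_j+\dv\sigma_j+g_j,\qquad \|\phi_j\|_\infty+\|\sigma_j\|_\infty\le\eta'R,
$$
and such that $\|g_j\|_{B'}\le\eta'$ and $\|\nabla\phi_j\|_{B'}\le C$ on all balls of radius at least $R$. The last bound follows from \eqref{UE} and the energy estimate in $L^2(X)$, so $C$ is independent of $b_0$ and $\eta'$. Let $Z$ have columns $e_j+\nabla\phi_j$.

Put $\widetilde B=\frac72B$. Let $w_1$ and $w_0$ solve the equations with coefficients $b_0$ and $\overline b$ in $\widetilde B$, with boundary data $w$. The bounds on $w_0$ in $3B$ follow from interior estimates. By Meyers' estimates \cite{Me}, the $L^{2+c}$ averages of $\nabla w$ and $\nabla w_0$ over $\widetilde B$ are bounded by $C$. The energy estimate and H\"older's inequality then give $\|\nabla(w-w_1)\|_{\widetilde B}\le C\delta^c$.

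For small $t>0$, let $\zeta$ be a standard cut-off function which vanishes within distance $tr$ of $\partial\widetilde B$ and equals $1$ beyond distance $2tr$. Put $W=w_0+\zeta\phi_j\partial_jw_0$. Then
$$
b_0\nabla W=\overline b\nabla w_0+\dv(\zeta\,\partial_jw_0\,\sigma_j)+E,
$$
where
$$
E=(1-\zeta)(b_0-\overline b)\nabla w_0+\zeta\,\partial_jw_0\,g_j+(b_0\phi_j-\sigma_j)\nabla(\zeta\partial_jw_0).
$$
The first two terms in $b_0\nabla W$ are divergence-free. Interior estimates for $w_0$ give $\|E\|_{\widetilde B}\le C(t^c+t^{-C}\eta')$. Since $w_1-W\in H_0^1(\widetilde B)$, the same bound holds for $\|\nabla(w_1-W)\|_{\widetilde B}$.

On $3B$ we have $|W-w_0|\le C\eta'r$ and $|\nabla W-Z\nabla w_0|\le C\eta'$. It remains to choose $\delta$, $t$, and then $\eta'$ small.
\end{proof}

We use the following case of Shen's real-variable theorem \cite[Section 4.2]{Sh}.

\begin{theorem}\label{real}
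Let $2<q<\infty$, $F\in L^2(4B_0)$ and $f\in L^q(4B_0)$. Suppose that for every ball $B\subset2B_0$ with $|B|\le c(d)|B_0|$ one has $|F|\le F_B+R_B$ on $2B$, where $F_B,R_B\ge0$ and
$$
\sup_{2B}R_B\le C_2(\|F\|_{4B}+\|f\|_{4B}),\qquad \|F_B\|_{2B}\le C_2\|f\|_{4B}+\eta\|F\|_{4B}.
$$
If $\eta\le\eta_0(d,q,C_2)$, then
$$
\Big(\fint_{B_0}|F|^q\Big)^{1/q}\le C\|F\|_{4B_0}+C\Big(\fint_{4B_0}|f|^q\Big)^{1/q}.
$$
\end{theorem}

Write $M_Rg(x)=\|g\|_{B(x,R)}$.

\begin{theorem}\label{large}
For $2<q<\infty$ there is $\delta=\delta(q,d,m,\mu)>0$ with the following property. Let $\mathcal B$ be a finite family of continuous elliptic fields on $X$, and let $R\ge R(\mathcal B,q)$. Let $b$ be a measurable elliptic field on $\R^d$. Suppose that for every ball $B$ of radius at least $R$ there are $b_0\in\mathcal B$ and $\omega\in X$ with $\|b-b_0(\tau_\cdot\omega)\|_B\le\delta$.

If $B_0$ has radius at least $R$ and $\dv(b\nabla w+f)=0$ in $8B_0$, then
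$$
\Big(\fint_{B_0}(M_R\nabla w)^q\Big)^{1/q}\le C\|\nabla w\|_{8B_0}+C\Big(\fint_{8B_0}|f|^q\Big)^{1/q},
$$
where $C$ depends only on $q,d,m,\mu$.
\end{theorem}

\begin{proof}
We apply Theorem \ref{real} to $F=M_R\nabla w$. Let $B$ have radius $r$.

Suppose that $r<R$. If $y\in2B$ and $z\in B(y,R)$, then $|4B\cap B(z,R)|\ge cr^d$. By Fubini's theorem, $\sup_{2B}F\le C\|F\|_{4B}$. So we may take $R_B=F$ and $F_B=0$.

Suppose that $r\ge R$. Fubini's theorem now gives $\|\nabla w\|_{4B}\le C\|F\|_{4B}$. Let $w'$ solve $\dv(b\nabla w')=0$ in $4B$ with boundary data $w$, so that $\|\nabla(w-w')\|_{4B}\le C\|f\|_{4B}$. Apply Lemma \ref{linear} to $w'$, and set
$$
R_B=M_R(Z\nabla w_0),\qquad F_B=M_R(\nabla w-Z\nabla w_0)\quad\text{on }2B.
$$
Then $\sup_{2B}R_B\le C(\|F\|_{4B}+\|f\|_{4B})$ and $\|F_B\|_{2B}\le C\|f\|_{4B}+C\eta\|F\|_{4B}$.

These constants depend only on $d,m,\mu$. We may therefore fix $\eta$, and then $\delta$, before $\mathcal B$ is given. Finally we take $R\ge\max_{b_0\in\mathcal B}R(b_0,\eta)$.
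\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-CZ}]
Let $X$ be the hull of $A$. Then $A$ is a realization of a continuous field $b_0$ on $X$. Apply Theorem \ref{large} with $\mathcal B=\{b_0\}$. On balls of radius at most $CR$, use instead the classical $W^{1,q}$ estimates for uniformly continuous coefficients. In particular, solutions of the homogeneous system satisfy $\fint_{B(x,R/2)}|\nabla u|^q\le C(M_R\nabla u(x))^q$. After integration, covering and rescaling, we obtain
\begin{equation}\label{RH}
\Big(\fint_B|\nabla u_\e|^q\Big)^{1/q}\le C\|\nabla u_\e\|_{2B}\quad\text{whenever }\dv(A(x/\e)\nabla u_\e)=0\text{ in }2B,
\end{equation}
for every $2<q<\infty$, with $C=C(q,A)$. The same is true for the adjoint system.

In \cite[Section 6]{AS}, the global Dirichlet and Neumann estimates are deduced from two inputs. One is \eqref{RH}. The other is the boundary H\"older estimate of every order less than $1$, which holds for all uniformly almost-periodic $A$ by \cite[Lemma 6.1]{AS}; see also \cite{Zh}. The decay condition of \cite{AS} is used there only to obtain \eqref{RH}. The theorem follows.
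\end{proof}

\section{Lipschitz estimates and proof of Theorem \ref{thm-Lip}}

With arbitrary frequencies the error in homogenization need not be small on a given scale. We show that it is small on all but a few scales. Constants in this section depend only on $d,N,\mu,K_0$.

Let $K\ge2$. Call $r>0$ \emph{$K$-regular} if there is no $n\in\Z^N$ with
$$
|n|\le K\quad\text{and}\quad K^{-N-2}\le r|M^Tn|\le K^2.
$$
We will use an elementary fact. If $n_1,\dots,n_i\in\Z^N$ are linearly independent and have length at most $K$, then
\begin{equation}\label{Cramer}
y=\sum_jc_jn_j\quad\Longrightarrow\quad|c_j|\le K^{N-1}|y|.
\end{equation}
This follows from Cramer's rule, because the Gram determinant is a positive integer.

\begin{lemma}\label{count}
At most $C\log K$ of the radii $\gamma^j$, $j\in\Z$, fail to be $K$-regular.
\end{lemma}

\begin{proof}
Choose $n_1,\dots,n_N$ successively, so that $n_i$ minimizes $|M^Tn|$ among the integer vectors with $|n|\le K$ outside the span of $n_1,\dots,n_{i-1}$. Put $m_i=|M^Tn_i|$. Suppose that $0<|n|\le K$, and let $i$ be the least index for which $n$ lies in the span of $n_1,\dots,n_i$. Then $m_i\le|M^Tn|\le NK^Nm_i$, by minimality and \eqref{Cramer}. So the radii that are not $K$-regular lie in $N$ intervals of logarithmic length at most $C\log K$.
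\end{proof}

\begin{lemma}\label{good}
Let $K\ge C$ and let $r$ be $K$-regular. If $\dv a(\theta+Mx,\nabla u)=0$ in $B_{r/2}$, then there are an $x$-independent map $\overline a\in\mathcal M$ and a solution of $\dv\overline a(\nabla\overline u)=0$ in $B_{r/8}$ such that
$$
r^{-1}\|u-\overline u\|_{B_{r/8}}\le CK^{-c}\|\nabla u\|_{B_{r/2}}.
$$
\end{lemma}

\begin{proof}
The hypotheses are preserved when $a$ is replaced by $a_\lambda$, $\lambda>0$. So we may assume that $\|\nabla u\|_{B_{r/2}}=1$.

\emph{Step 1: freezing the slow frequencies.} Let $W\subset\R^N$ be the span of those $n\in\Z^N$ with $|n|\le K$ and $r|M^Tn|<K^{-N-2}$. Let $M'$ be the composition of $M$ with the orthogonal projection onto $W^\perp$. By \eqref{Cramer}, $r|M-M'|\le CK^{-3}$. Since $r$ is $K$-regular, each $n$ with $|n|\le K$ satisfies
\begin{equation}\label{gap}
M'^Tn=0\quad\text{or}\quad r|M'^Tn|\ge K.
\end{equation}

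\emph{Step 2: the frozen cell problem.} Let $V'$ consist of the fields in $L^2(\T^N)$ whose $n$-th Fourier coefficient is a multiple of $M'^Tn$ for each $n$. By monotonicity there is a unique $v'_p\in p+V'$ such that $q_p=a(\cdot,v'_p)$ is orthogonal to $V'$. Comparing $v'_p$ with its translates and using \eqref{theta-Lip}, we get
\begin{equation}\label{H1}
\|v'_p\|_{H^1(\T^N)}+\|q_p\|_{H^1(\T^N)}\le C|p|.
\end{equation}

Let $\overline a(\theta',p)$ be the sum of the Fourier modes of $q_p$ with $M'^Tn=0$. This is the conditional expectation of $q_p$ given the invariant sets of the flow $\theta'\mapsto\theta'+M'x$. Multiplication by bounded invariant functions preserves $V'$, so \eqref{mono} holds with this conditional expectation in place of $\E$. Hence $\overline a(\theta',\cdot)\in\mathcal M$ for almost every $\theta'$. (We define it first for rational $p$ and extend by continuity.)

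Now truncate $v'_p-p$ and $q_p-\overline a(\cdot,p)$ to the modes $|n|\le K$ and divide by the frequencies $M'^Tn$. By \eqref{gap} and \eqref{H1}, this produces trigonometric polynomials $\phi_p$ and $\sigma_p$, the latter skew-symmetric, with
$$
r^{-1}\big(\|\phi_p\|_{L^2}+\|\sigma_p\|_{L^2}\big)+\|a(\cdot,p+\nabla\phi_p)-\overline a(\cdot,p)-\dv\sigma_p\|_{L^2}\le C|p|/K.
$$
Here the norms are taken on $\T^N$ and the derivatives along the flow of $M'$.

\emph{Step 3: choice of a phase.} Let $s=K^{-1/(N+1)}$, and let $h$ be small. Integrate the last bound over $x\in B_r$, sum over $p\in P_h$, and use Chebyshev's inequality. We find $\theta'$ with $|\theta'-\theta|\le s$ such that $\overline a(\theta',\cdot)\in\mathcal M$ and, for the maps $a(\theta'+M'x,p)$ and $\overline a(\theta',p)$,
$$
e_{B_r}(p)\le Ch^{-C}s^{-N}K^{-1}=Ch^{-C}s\quad\text{for all }p\in P_h.
$$
We will take $h$ to be a small power of $s$, so that the right side is less than $1$. Then \eqref{Cacc} gives $\|p+\nabla\phi_p\|_{B_{r/2}}\le Ch^{-d}$.

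On $B_{r/2}$ the phases $\theta'+M'x$ and $\theta+Mx$ differ by at most $Cs$. By \eqref{theta-Lip}, we still have $e_{B_{r/2}}(p)\le Ch^{-C}s$ for the original map $a(\theta+Mx,p)$, with the same $\overline a$. The result follows from Lemma \ref{Minty} with $h=s^c$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-Lip}]
The constants do not depend on $M$ or $\theta$. After translating and dilating, it suffices to bound $|\nabla u(0)|$ when $u$ is a solution in $B_1$ and $0$ is a Lebesgue point of $\nabla u$.

Let $r_j=\gamma^j$. By Lemma \ref{good}, there are solutions $\overline u_j$ of $x$-independent equations in the class $\mathcal M$ with
$$
r_j^{-1}\|u-\overline u_j\|_{B_{r_j/8}}\le\eta_j\|\nabla u\|_{B_{r_j/2}},
$$
where $\eta_j\le CK^{-c}$ whenever $r_j$ is $K$-regular and $K\ge C$. Taking $\overline u_j$ constant shows that we may always assume $\eta_j\le C$. By Lemma \ref{count}, at most $Ck$ indices $j$ satisfy $\eta_j>C2^{-ck}$, for each $k\ge1$. Therefore $\sum_j\eta_j\le C$.

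Put $S_j=|\xi(r_j)|+2C_1H(r_j)$, where we may assume $C_1\ge1$. Lemma \ref{step} and Caccioppoli's inequality give $S_{j+1}\le(1+C\eta_j)S_j$. Hence
$$
\|\nabla u\|_{B_{r_j/2}}\le CS_j\le CS_0\le C\|\nabla u\|_{B_1}\quad\text{for all }j\ge0.
$$
Let $j\to\infty$.
\end{proof}

\section{Linearized equations and proof of Theorems \ref{thm-Q}, \ref{thm-U} and \ref{thm-Liou}}

Assume (Q) or (U). We call an entire solution $u$ of \eqref{EL} \emph{admissible} if
$$
\limsup_{r\to\infty}r^{-1}\inf_c\|u-c\|_{B_r}<\infty.
$$
For almost every $\omega$, $\ell_p$ is admissible. Under (Q), Theorem \ref{thm-Lip} shows that admissible solutions have bounded gradients and that $|v_p|\le C|p|$. In that case constants below may depend on an upper bound for $\|\nabla u\|_\infty$, and $\Lambda_0$ is chosen large compared with this bound. Apart from this, they do not depend on $u$ or $\omega$.

\begin{lemma}\label{flat}
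For each $\eta>0$ there is $R$ such that every admissible $u$ satisfies
$$
H(r)\le\eta(1+|\xi(r)|)\quad\text{for all }r\ge R.
$$
The same holds for balls with any center. Moreover, $H(r)\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Let $\lambda=1+\|\nabla u\|_{B_{r/2}}\in\mathcal I$. Then $u/\lambda$ solves the equation for $a_\lambda$. By Lemmas \ref{approx}, \ref{Minty} and \ref{step}, for each $\eta'>0$ there is $R(\eta')$ such that
\begin{equation}\label{rec}
H(\gamma r)\le\tfrac12H(r)+\eta'(1+|\xi(r)|+H(r))\quad\text{for }r\ge R(\eta').
\end{equation}
Since $u$ is admissible, $H(r)$ and $\xi(r)$ stay bounded as $r\to\infty$. As $\eta'$ is arbitrary, \eqref{rec} gives $H(r)\to0$.

We may assume that $\eta\le1$ and $C_1\eta\le\frac1{10}$. Take $\eta'=\eta/5$. If $r\ge R(\eta')$ and $H(r)\le\eta(1+|\xi(r)|)$, then
$$
H(\gamma r)\le\tfrac9{10}\eta(1+|\xi(r)|)\le\eta(1+|\xi(\gamma r)|),
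$$
by \eqref{rec} and Lemma \ref{step}. Thus the desired inequality propagates downward from infinity to all $r\ge R(\eta')$. Other centers correspond to other choices of $\omega$.
\end{proof}

\begin{lemma}\label{structure}
For each $\delta>0$ there are $R$ and a finite family $\mathcal B$ of continuous elliptic fields on $X$ with the following property. For every admissible $u$ and every ball $B$ of radius at least $R$, there is $b_0\in\mathcal B$ with
$$
\|D_p^2L(\tau_\cdot\omega,\nabla u)-b_0(\tau_\cdot\omega)\|_B\le\delta.
$$
\end{lemma}

\begin{proof}
We first fix a threshold $\Lambda$ for the slope. Under (Q), let $\Lambda=\Lambda_0$. Under (U), choose $T$ so that $|D_p^2L-A_\infty|\le\delta/2$ for $|p|\ge T$.

The field $A_\infty$ is symmetric and Lipschitz along orbits. By \cite{GL}, the gradient of a nonconstant solution of $\dv(A_\infty\nabla w)=0$ is locally a Muckenhoupt weight, and so vanishes only on a null set. Thus $\PP(v^\infty_p=0)=0$ for $p\neq0$. By continuity of $p\mapsto v_p^\infty$ in $L^2(X)$ and compactness, for a given $\delta_1>0$ there is $\kappa>0$ with
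$$
\PP(|v_p^\infty|\le4\kappa)\le\delta_1^2\quad\text{for }\tfrac12\le|p|\le1.
$$
Choose $\Lambda\ge\max(2,T/\kappa)$ so that $\|v_p^\lambda-v_p^\infty\|_{L^2(X)}\le\kappa\delta_1$ for $\lambda\ge\Lambda$ and $|p|\le1$.

Now let $\eta>0$ be small, and let $\Phi$ be given by Lemma \ref{approx} with $K=1$. Let $\xi$ be the slope of $u$ on $2B$, and put $\lambda=1+|\xi|$ and $p=\xi/\lambda$. Let $(\phi,\sigma)\in\Phi$ correspond to $(\lambda,p)$. If $R$ is large, Lemma \ref{flat} and \eqref{Cacc} give
\begin{equation}\label{strong}
\|\lambda^{-1}\nabla u-p-\nabla\phi\|_B\le C\eta.
\end{equation}

\emph{Case $\lambda\le\Lambda$.} This is the only case under (Q). By \eqref{strong}, the field $D_p^2L(\cdot,\nabla u)$ is within $C\Lambda\eta$ of $D_p^2L(\cdot,\xi+\lambda\nabla\phi)$ in $\|\cdot\|_B$. (Under (Q), use that $\nabla u$ is bounded and that $D^2_pL$ is bounded and locally Lipschitz.) Choose $\eta$ so that $C\Lambda\eta\le\delta/2$. As $\xi$ and $\phi$ vary, the latter fields form a compact subset of $C(X)$. We put a finite $\delta/2$-net of this set into $\mathcal B$.

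\emph{Case $\lambda>\Lambda$.} Then $|p|\ge\frac12$, and we take $b_0=A_\infty$. Require also that $\eta\le\kappa\delta_1$. Where $|\nabla u|<T$ we have $\lambda^{-1}|\nabla u|\le\kappa$. By \eqref{strong}, this forces $|p+\nabla\phi|\le2\kappa$, except on a fraction $C\delta_1^2$ of $B$.

Apply \eqref{UE} to a continuous cut-off of $|p+\nabla\phi|/\kappa$. For large $R$, the fraction of $B$ on which $|p+\nabla\phi|\le2\kappa$ is at most
$$
\PP(|p+\nabla\phi|\le3\kappa)+\delta_1^2\le\PP(|v_p^\infty|\le4\kappa)+C\delta_1^2\le C\delta_1^2.
$$
Hence $\|D_p^2L(\cdot,\nabla u)-A_\infty\|_B\le\delta/2+C\delta_1$. It suffices to have taken $\delta_1=c\delta$.
\end{proof}

Let $b_p=D_p^2L(\cdot,v_p)$. For $f\in L^2(X;\R^d)$, let $T_pf$ be the unique element of $V$ such that
$$
\Pi(b_pT_pf+f)=0.
$$
The difference quotients of $v_p$ in a direction $e$ solve linear equations whose coefficients are bounded and converge to $b_p$ in measure. By the energy estimate they converge in $L^2(X)$, and
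\begin{equation}\label{deriv}
\partial_ev_p=e+T_p(b_pe).
\end{equation}

\begin{lemma}\label{Tp}
For every $2<q<\infty$ we have, locally uniformly in $p$,
$$
\|v_p\|_{L^q(X)}\le C_q,\qquad \|T_pf\|_{L^q(X)}\le C_q\|f\|_{L^{2q}(X)}.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{structure} with $u=\ell_p$, almost every realization of $b_p$ satisfies the hypothesis of Theorem \ref{large}. The realization of $T_pf$ is a gradient $\nabla w$ with $\dv(b_p\nabla w+f)=0$. Let the radius of $B_0$ tend to infinity in Theorem \ref{large} and use the ergodic theorem. Since $M_1\le R^{d/2}M_R$, we obtain
\begin{equation}\label{avg}
\|M_1T_pf\|_{L^q(X)}\le C_q\|f\|_{L^q(X)}\quad\text{for all }2<q<\infty.
\end{equation}
As $v_0=0$, integrating \eqref{deriv} along the segment from $0$ to $p$ shows that $Y=1+M_1v_p$ is bounded in every $L^q(X)$.

The map $a$ satisfies $|\nabla_xa(\tau_x\omega,p)|\le C|p|$. The classical $C^{1,\alpha}$ estimate for scalar equations \cite[Chapter 8]{Gi} therefore gives $\|v_p\|_{C^\alpha(B_{1/2})}\le CY$. This proves the first bound.

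It also shows that $\|b_p\|_{C^\alpha(B_{1/2})}\le CY$. So $b_p$ has small oscillation on balls of radius $c_qY^{-1/\alpha}$. The Calder\'on--Zygmund estimate on those balls yields
$$
\|T_pf\|_{L^q(B_{1/4})}\le C_qY^{C}\big(\|T_pf\|_{L^2(B_1)}+\|f\|_{L^q(B_1)}\big).
$$
Take the expectation of the $q$-th power. The second bound follows from H\"older's inequality and \eqref{avg} with exponent $2q$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-U}]
Let $\mathcal L=\bigcap_{q<\infty}L^q(X)$, a Fr\'echet algebra. By Lemma \ref{Tp}, the operators $T_p$ are equicontinuous on $\mathcal L$, locally in $p$. By \eqref{deriv}, the maps $p\mapsto v_p$ and $p\mapsto b_p$ are locally Lipschitz into $\mathcal L$. We also have the identity
$$
T_{p'}-T_p=T_{p'}(b_{p'}-b_p)T_p.
$$
By induction on $k\ge0$, it implies the following: if $b_p$ and $f_p$ are $C^k$ functions of $p$ with values in $\mathcal L$, then so is $T_pf_p$. For $k\ge1$ its derivative is $T_p\big((\partial b_p)T_pf_p+\partial f_p\big)$.

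Suppose now that $v_p$ is $C^k$ into $\mathcal L$. Then so is $b_p$, because all derivatives of $D_p^2L$ in $p$ are bounded. By \eqref{deriv}, $v_p$ is $C^{k+1}$. Thus $v_p$ is $C^\infty$ into $\mathcal L$, and $D\overline L(p)=\E\,a(\cdot,v_p)$ is $C^\infty$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-Q}]
We repeat the preceding proof with the additional parameter $h\in\R^N$. The translate $v_{p,h}=v_p(\cdot+h)$ is the cell solution for $L(\cdot+h,\cdot)$. The associated operator $T_{p,h}$ is conjugate to $T_p$ by a translation, so it satisfies Lemma \ref{Tp}. In addition to \eqref{deriv}, we have
$$
\partial_{h_i}v_{p,h}=T_{p,h}\big((\partial_{\theta_i}a)(\cdot+h,v_{p,h})\big).
$$
Since $|v_p|\le C|p|$, only local bounds on the derivatives of $L$ are needed. The same induction shows that $(p,h)\mapsto v_p(\cdot+h)$ is $C^\infty$ into $\mathcal L$. So all derivatives of $v_p(\theta)$ in $(p,\theta)$ are locally square integrable. By the Sobolev imbedding, $v\in C^\infty(\R^d\times\T^N)$. Hence $\overline L\in C^\infty$.

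Suppose that $L$ is analytic in $p$. Fix $p_0$ and an integer $s>N/2$, and put $V^s=V\cap H^s(\T^N)$. The projection $\Pi$ is a Fourier multiplier, so it is bounded on $H^s$. Consider
$$
\mathcal G:\R^d\times V^s\to V^s,\qquad\mathcal G(p,\Psi)=\Pi a(\cdot,p+\Psi).
$$
Cauchy's estimates and the smoothness of $v_{p_0}$ give $\|D_p^ka(\cdot,v_{p_0})\|_{H^s}\le C^{k+1}k!$. As $H^s$ is a Banach algebra, $\mathcal G$ is analytic near $(p_0,v_{p_0}-p_0)$.

The derivative of $\mathcal G$ in $\Psi$ at this point is $\Pi b_{p_0}$. It is invertible on $V$ by the Lax--Milgram theorem. It is also invertible on $V^s$: the field $b_{p_0}$ is smooth and $\Pi$ commutes with translations, so we may take difference quotients in $\theta$ and apply the energy estimate $s$ times.

By the analytic implicit function theorem and the uniqueness of $v_p$, the map $p\mapsto v_p\in H^s$ is analytic near $p_0$. Therefore $D\overline L(p)=\E\,a(\cdot,v_p)$ is analytic.

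If $L$ is analytic in both variables, the same argument shows that $(p,h)\mapsto v_p(\cdot+h)\in H^s\subset C(\T^N)$ is analytic. Evaluating at $\theta=0$ completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-Liou}]
By Theorem \ref{thm-U} and the Sobolev imbedding in $p$, we may choose $v_p(\omega)$ smooth in $p$, with $\sup_{|p|\le K}|D_p^jv_p|\in L^2(X)$ for all $j$ and $K$. For almost every $\omega$, the solutions $\ell_p$ are then defined for all $p$ simultaneously.

The field $D_pv_p-I$ is potential and has mean zero. Apply the ergodic theorem to it for rational $p$, and use the bound on $D_p^2v_p$ to make the convergence uniform in $|p|\le K$. Integrating in $p$, we obtain for almost every $\omega$ and every $K$
\begin{equation}\label{sub}
\sup_{\substack{|p|,|p'|\le K\\p\ne p'}}\ \frac{\inf_c\|\ell_p-\ell_{p'}-(p-p')\cdot x-c\|_{B_r}}{r\,|p-p'|}\to0\quad\text{as }r\to\infty.
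\end{equation}
Under (Q) this holds for every $\omega$, by Theorem \ref{thm-Q} and \eqref{UE}.

Let $u$ be as in the theorem. Choose $K>4\limsup_{r\to\infty}|\xi(r)|$, and set
$$
J(r)=r^{-1}\min_{|p|\le K,\;c\in\R}\|u-\ell_p-c\|_{B_r}.
$$
By Lemma \ref{flat} and \eqref{sub} with $p'=0$, we have $J(r)\to0$. For large $r$ the minimum is attained at some $|p|\le K/2$.

For this $p$, the function $w=u-\ell_p$ solves $\dv(b\nabla w)=0$, where $b=\int_0^1D_p^2L(\cdot,\nabla\ell_p+t\nabla w)\,dt$. Moreover,
$$
\|b-D_p^2L(\cdot,\nabla\ell_p)\|_{B_{r/2}}\le C\|\nabla w\|_{B_{r/2}}\le CJ(r).
$$
Given $\eta>0$, Lemma \ref{structure} shows that Lemma \ref{linear} applies with $4B=B_{r/2}$, for all large $r$. Let $z=\nabla w_0(0)$. Then $|z|\le CJ(r)$ and, for $0<t<\frac14$,
$$
(tr)^{-1}\inf_c\|w-z\cdot x-c\|_{B_{tr}}\le C(t+\eta t^{-1-d/2})J(r).
$$
Fix $t$, and then $\eta$, so that the right side is at most $\frac14J(r)$. By \eqref{sub} we may replace $z\cdot x$ by $\ell_{p+z}-\ell_p$. This gives $J(tr)\le\frac12J(r)$ for all large $r$.

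Iterating from infinity, we find that $J(r)=0$ for all large $r$. So $u-\ell_{p(r)}$ is constant on $B_r$. By \eqref{sub}, $p(r)$ is eventually independent of $r$.
\end{proof}

\section{Examples and proof of Theorem \ref{thm-ex}}

It suffices to construct $A$ for $d=2$. In higher dimensions we add dummy variables and use ${\rm diag}(A,I)$.

For an orientation-preserving diffeomorphism $f=(f^1,f^2)$ of $\R^2$, let
$$
A_f=(\det Df)\,(Df^TDf)^{-1}.
$$
Then $A_f\nabla f^1$ is a row of the cofactor matrix of $Df$, so $\dv(A_f\nabla f^1)=0$.

Our building block is a smoothed version of the radial map in Meyers' example \cite{Me}. Let $0<\alpha<1$ and $R\ge4$. Let $\chi\in C_0^\infty((1,R))$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[2,R/2]$, with derivatives bounded independently of $R$. Define
$$
S_{\alpha,R}(x)=x\exp\Big((1-\alpha)\int_{|x|}^\infty\chi(t)\,\frac{dt}t\Big).
$$
This map is the identity outside $B_R$. On $B_1$, which we call its \emph{core}, it is a dilation by a factor at least $(R/4)^{1-\alpha}$. The radial and tangential eigenvalues of $A_S$, $S=S_{\alpha,R}$, are $1/s$ and $s$, where $s=1-(1-\alpha)\chi(|x|)\in[\alpha,1]$. Hence $A_S$ is bounded in every $C^k$ norm, uniformly in $R$. As $\alpha\to1$, $A_S-I$ tends to zero in every $C^k$ norm, uniformly in $R$.

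In both examples we construct diffeomorphisms $f_k$ such that $f_k(x)-x$ is $P_k\Z^2$-periodic, where $P_{k-1}$ divides $P_k$. We start from $f_0(x)=x$ and $P_0=4$. The space $X$ is the inverse limit of the tori $\R^2/P_k\Z^2$, with its Haar measure. The limits $A=\lim A_{f_k}$ and $w=\lim\nabla f_k^1$ will exist in $L^2(X)$, with $A$ elliptic. Then
\begin{equation}\label{w}
w\in e_1+V,\qquad\Pi(Aw)=0.
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{thm-ex}(i)]
Let $f_k=\varphi_k\circ f_{k-1}$, where $\varphi_k$ is a $P_k\Z^2$-periodic array of copies of $S_{\alpha_k,R_k}$. Then
$$
A_{f_k}=(\det Df_{k-1})\,Df_{k-1}^{-1}\,(A_{\varphi_k}\circ f_{k-1})\,Df_{k-1}^{-T}.
$$
We choose the parameters in the following order.
\begin{enumerate}
\item Take $\alpha_k$ so close to $1$ that $\|A_{f_k}-A_{f_{k-1}}\|_{C^k}\le2^{-k-1}$, whatever the values of $R_k$ and $P_k$.
\item Take $R_k$ so large that $|\nabla f_k^1|\ge k$ on the preimage of the cores under $f_{k-1}$. Once $P_k$ is chosen, this set has some density $d_k>0$.
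\item Take $P_k$ so large that $\|Df_k-Df_{k-1}\|_{L^2(X)}\le2^{-k}$, and that $Df_k\ne Df_{k-1}$ only on a set of density at most $2^{-k}\min_{j<k}d_j$.
\end{enumerate}
Then $A$ is smooth, elliptic and uniformly almost-periodic, with bounded derivatives. Also $\PP(|w|\ge k)\ge d_k/2$ for every $k$, so $w$ is unbounded.

Let $g(p)=|p|^2(1+|p|^2)^{-2}$. For a sequence $s=(s_j)_{j\ge2}$ of signs, put
$$
G_s=\epsilon\sum_{j\ge2}s_jg^j,\qquad L_s=\tfrac12Ap\cdot p+G_s(p).
$$
In a complex strip about $\R^d$, the function $g$ is holomorphic, has modulus at most $\frac12$, and tends to zero at infinity. So for a small fixed $\epsilon>0$, every $L_s$ satisfies \eqref{convex} and (U).

By Theorem \ref{thm-U}, $\overline L_s$ is smooth. Since $b_0=A$ at $p=0$, that theorem together with \eqref{deriv} and \eqref{w} also gives $t^{-1}v^s_{te_1}\to w$ in every $L^q(X)$ as $t\to0$. Here $v^s_p$ denotes the cell solution for $L_s$.

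Suppose that $s_j=s'_j$ for $j<k$. By \eqref{Lbar},
$$
\E\,(G_s-G_{s'})(v^s_{te_1})\le\overline L_s(te_1)-\overline L_{s'}(te_1)\le\E\,(G_s-G_{s'})(v^{s'}_{te_1}).
$$
Since $G_s-G_{s'}=\epsilon(s_k-s_k')|p|^{2k}+O(|p|^{2k+2})$ on $\R^d$, it follows that
$$
\overline L_s(te_1)-\overline L_{s'}(te_1)=\epsilon(s_k-s'_k)\,t^{2k}\,\E|w|^{2k}+o(t^{2k}).
$$
Thus the Taylor coefficient $c_{2k}$ of $t\mapsto\overline L_s(te_1)$ depends only on $s_2,\dots,s_k$, and it changes by $2\epsilon\,\E|w|^{2k}$ when $s_k$ is reversed. Choose the signs successively so that $|c_{2k}|\ge\epsilon\,\E|w|^{2k}$. As $w$ is unbounded, $|c_{2k}|^{1/2k}\to\infty$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-ex}(ii)]
Fix $\alpha\in(0,1)$ and $q$ with $2/(1-\alpha)<q<2+\beta$. Let $R_k=P_{k-1}$ and $P_k=2^{k+2}R_k$.

Inductively, $f_{k-1}$ is the identity near the lines of the $P_{k-1}$-grid. In each $P_k$-cell, replace $f_{k-1}$ on the central square of side $2R_k$ by a copy of $S_{\alpha,R_k}$. This square is a union of $P_{k-1}$-cells, so the result $f_k$ is a smooth diffeomorphism. The modified set has density $4^{-k-1}$.

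We have $|Df_k|^2\le(2/\alpha)\det Df_k$. On each modified square, both $\det Df_k$ and $\det Df_{k-1}$ have mean value $1$. Hence $\|Df_k-Df_{k-1}\|^2_{L^2(X)}\le C4^{-k}$. The fields $A_{f_k}$ are uniformly elliptic, have uniformly bounded derivatives, and converge in $L^2(X)$. For almost every $\omega$ their realizations are eventually constant in $k$ on each compact set. So $A$ is almost-periodic in the sense of Besicovitch and has the stated regularity.

A fixed proportion of the cores created at step $k$ are never modified. Therefore
$$
\E|w|^q\ge cP_k^{-2}R_k^{q(1-\alpha)}\ge c\,4^{-k}R_k^{q(1-\alpha)-2}\to\infty,
$$
since $R_k$ grows faster than exponentially. Thus $w\notin L^q(X)$.

Let $G(p)=\epsilon|p|^4/(1+|p|^2)$, with $\epsilon>0$ so small that \eqref{convex} holds. Put $\Delta(t)=\overline L(te_1)-\frac12t^2\,\E[Aw\cdot w]$ for $t>0$. By \eqref{w},
$$
\Delta(t)=\min_{v\in te_1+V}\E\big[\tfrac12A(v-tw)\cdot(v-tw)+G(v)\big].
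$$
Taking $v=tw$ and using dominated convergence, we see that $0\le\Delta(t)=o(t^2)$.

On the other hand, where $|tw|\ge2$, either $|v-tw|\ge|tw|/2$ or $|v|\ge|tw|/2\ge1$. In both cases the integrand is at least $c|tw|^2$. So
$$
\Delta(t)\ge ct^2\,\E\big[|w|^2\mathbf 1_{\{|w|\ge2/t\}}\big].
$$
If $\overline L$ were $C^{2,\beta}$ near $0$, then $\Delta(t)=o(t^2)$ would force $\Delta(t)=O(t^{2+\beta})$. This would give $\PP(|w|\ge y)\le Cy^{-2-\beta}$ for large $y$, and hence $w\in L^q(X)$, a contradiction.
\end{proof}

\end{document}
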